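\documentclass[10pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{latexsym}

\newcommand{\QED}{\hspace*{\fill}$\Box$\medskip}
\newcommand{\Proof}{\noindent{\bf Proof:}\; }
\newcommand{\R}{{\mathbb R}}
\newcommand{\rd}{{\rm d}}
\newcommand{\pd}{\partial}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cZ}{{\mathcal Z}}

\newtheorem{dfn}{Definition}[section]
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{cor}[dfn]{Corollary}

\begin{document}

\title{Mass quantization and prescribed multiple collapse
for the planar Keller--Segel equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
When a solution of the parabolic-elliptic Keller--Segel equation in the plane blows up in
finite time, an integer multiple of the mass $8\pi$ collapses into each of finitely many
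points. Only the multiples $8\pi$ and $16\pi$ were known to occur. We prove that all
multiples occur. In fact, the points, their multiplicities, and the blowup time can be
prescribed arbitrarily, for any total mass larger than the collapsing mass. The proof is a
degree argument. Its compactness comes from counting quanta of mass and from a local
virial inequality with the exact constant $8\pi$, which shows that the blowup time depends
continuously on the initial data.
\end{abstract}

\section{Mass quantization and its converse}
\label{quant}

The first aim of this note is to determine which singular measures can be created by the
Keller--Segel equation on $\R^2$,
\begin{equation}\label{KS}
\pd_t u = \Delta u - {\rm div}(u\nabla\Phi_u), \qquad
\nabla\Phi_u(x) = -\frac1{2\pi}\int_{\R^2}\frac{x-y}{|x-y|^2}\,u(y)\,\rd y ,
\end{equation}
where $u\geq0$ and $\Delta=\pd_1^2+\pd_2^2$.
Here the mass density $u$ behaves like the energy density in Wehrheim's quantization
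principle \cite{W}: It satisfies a mean value inequality wherever the local mass is below a
fixed quantum, so every singular point uses up at least one quantum. The quantum is
$8\pi$, and the mass collapsing at a point is known to be $8\pi n$ with an integer $n$.
Seki, Sugiyama, and Vel\'azquez \cite{SSV} predicted by formal asymptotics that higher
multiplicities $n$ occur. Collot, Ghoul, Masmoudi, and Nguyen \cite{CGMN2} proved this for
$n=2$. To our knowledge every case $n\geq3$ has been open.
The second aim is to prove a counterpart of the mean value inequality, which forces
blowup as soon as the quantum is exceeded, by however little. Both inequalities are stated
and proven in section~\ref{ineq}, which does not use the results of the present section.

We first recall the standard local theory, which follows by contraction from
$\|\nabla\Phi_u\|_\infty^2\leq C\|u\|_1\|u\|_\infty$; see e.g.\ \cite{Wei} and its references.
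Let $X$ be the set of nonnegative, nonzero functions in $L^1\cap L^\infty(\R^2)$, with the
norm topology. Each $u_0\in X$ generates a unique solution $u(t)\in X$ on a maximal
interval $[0,T^*(u_0))$. It is smooth and positive for $t>0$, its mass $M=\int u(t)$ is
constant, and $\|u(t)\|_\infty$ is unbounded if $T^*(u_0)<\infty$. The function $T^*$ is
lower semicontinuous, and $(u_0,t)\mapsto u(t)\in L^1$ is continuous on
$\{0\leq t<T^*(u_0)\}$. The scaling $u\mapsto\ell^2u(\ell x,\ell^2t)$ preserves the equation
and the mass.

For $\phi\in W^{2,\infty}(\R^2)$, symmetrization in $x$ and $y$ gives
\begin{equation}\label{weak}
\frac{\rd}{\rd t}\int\phi\,u
= \int\Delta\phi\;u-\frac1{4\pi}\iint H_\phi(x,y)\,u(x)u(y),
\end{equation}
where $H_\phi(x,y)=(\nabla\phi(x)-\nabla\phi(y))\cdot(x-y)/|x-y|^2$ is bounded by
$\|\nabla^2\phi\|_\infty$. So the measures $\mu_t=u(t)\,\rd x$ satisfy
\begin{equation}\label{lip}
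\Bigl|\int\phi\,\rd\mu_t-\int\phi\,\rd\mu_s\Bigr|
\leq C(M)\,\|\nabla^2\phi\|_\infty\,|t-s| .
\end{equation}
We write $\wto$ for convergence of measures against compactly supported continuous
functions. If $T=T^*(u_0)$ is finite, then by (\ref{lip}) the $\mu_t$ are tight and
converge as $t\to T$ to a measure $\mu_T$ of mass $M$. Moreover, if $u_0^k\to u_0$ in $X$,
then
\begin{equation}\label{conv}
\mu^k_{t_k}\wto\mu_t\qquad\text{whenever}\quad
t_k\leq T^*(u_0^k),\quad t_k\to t\leq T^*(u_0),\quad t<\infty .
\end{equation}
To see this, use (\ref{lip}) to compare with a fixed time slightly before $t$, or with
time $0$ if $t=0$. Our main result is the following.

\begin{thm}\label{thm main}
Let $x_1,\ldots,x_N\in\R^2$ be $N\geq1$ points, not necessarily distinct. Let $T>0$ and
$M>8\pi N$. Then there exists a nonnegative $u_0\in C^\infty_c(\R^2)$ of mass $M$ such that
$T^*(u_0)=T$ and
$$
u(t)\;\wto\; 8\pi\sum_{j=1}^N\delta_{x_j}+f\,\rd x\qquad\text{as}\;\; t\to T ,
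$$
with $f\in L^1(\R^2)$. On $\R^2\setminus\{x_1,\ldots,x_N\}$ the convergence is locally
uniform.
\end{thm}

The choice $x_1=\ldots=x_N$ gives a collapse of mass $8\pi N$ at one point.
Lemma~\ref{lem quant} below shows that no other singular parts are possible and that
$M>8\pi N$ is necessary. So the theorem gives the complete list.

Let $B_r(x)$ denote the open disc, and $B_r=B_r(0)$. We call $\xi\in\R^2$ a
{\bf supercritical point} of a finite measure $\mu$ if
$$
\mu(B_r(\xi))>8\pi\qquad\text{for all}\;\; r>0 .
$$
This includes an atom of mass exactly $8\pi$ that is surrounded by a positive density.
We will use section~\ref{ineq} in two ways. Theorem~\ref{thm mean} bounds $u$ and
$\nabla\Phi_u$ wherever the local mass stays below $8\pi$. Corollary~\ref{cor super} says
that $T^*(u_0^k)\to0$ for any data of bounded mass that converge to a measure with a
supercritical point. Together they give a short proof of the following known result.

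\begin{lem}\label{lem quant}
Let $u_0\in X$ and suppose that $T=T^*(u_0)<\infty$. Then there are a finite nonempty set
$S\subset\R^2$ and integers $n(x)\geq1$ such that
$$
\mu_T=\sum_{x\in S}8\pi n(x)\,\delta_x+f\,\rd x .
$$
On $\R^2\setminus S$ the function $f$ is positive and $u(t)\to f$ locally uniformly. In
particular, every point of $S$ is supercritical for $\mu_T$.

Moreover, let $x_0\in S$ and $n=n(x_0)$. Then every sequence of times $t\to T$ has a
subsequence along which
\begin{equation}\label{tangent}
(T-t)\,u\bigl(x_0+\sqrt{T-t}\;\cdot\,,t\bigr)\;\wto\;8\pi\sum_{j=1}^n\delta_{q_j},
\end{equation}
where the points $q_j$ are distinct and $\sum_j|q_j|^2=4n(n-1)$.
\end{lem}
\Proof
Let $S$ be the set of atoms of $\mu_T$ of mass at least $8\pi$. It has at most $M/8\pi$
elements. If $x\notin S$, then $\mu_T(B_{2r}(x))<8\pi$ for some $r>0$. By (\ref{lip}) we
have $\mu_t(B_r(x))\leq m<8\pi$ for all $t$ near $T$, so theorem~\ref{thm mean} bounds $u$
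and $\nabla\Phi_u$ near $(x,T)$. By proposition~\ref{prp linear}, $u$ extends continuously
to $t=T$ near $x$, with a positive limit. By tightness the upper bound is uniform for large
$|x|$. Since $u$ is unbounded, $S$ cannot be empty.

Now fix $x_0\in S$, let $m_0=\mu_T(\{x_0\})$, and for a sequence $\ell_k\to0$ put
$$
u_k(x,s)=\ell_k^2\,u(x_0+\ell_kx,\,T+\ell_k^2s),\qquad s\in(-2,0].
$$
At $s=0$ this means the rescaled measure $\mu_T$. By (\ref{lip}), a subsequence satisfies
$u_k(s)\wto\nu_s$ for all $s$, and the $\nu_s$ satisfy (\ref{lip}) for compactly supported
$\phi$. We have $\nu_0=m_0\delta_0$, so cutoff functions at large scales show that every
$\nu_s$ has mass $m_0$.

The set $Z=\{(x,s)\,|\,\nu_s(\{x\})\geq8\pi\}$ has finite time slices $Z_s$. As before,
$u_k$ and $\nabla\Phi_{u_k}$ are uniformly bounded near each point outside $Z$. Hence $Z$ is
closed in $\R^2\times(-2,0]$, and on its complement the $u_k$ converge locally uniformly to
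a continuous function $w\geq0$. We claim that $w=0$.
Let $G$ be the set of $s$ such that $w(\cdot,s)$ vanishes on $\R^2\setminus Z_s$.
If $w(x,s)=0$ at a single point, then the Harnack inequality for $u_k$ shows that $w$
vanishes on a cylinder $B_r(x)\times[s-r^2,s]$. So the zero set of $w$ in each connected
slice $\R^2\setminus Z_s$ is open and closed, and a single zero at time $s$ implies
$[s-r^2,s]\subset G$ for some $r>0$. Since $G$ is also closed in $(-2,0]$ and contains $0$,
the claim follows.

Thus $\nu_{-1}$ is a sum of atoms of mass at least $8\pi$. None of them has a larger mass,
by corollary~\ref{cor super} and $T^*(u_k(-1))=1$. This proves $m_0=8\pi n$ and
(\ref{tangent}).

Finally, fix $\phi_1\in C_c^\infty(B_2)$ equal to $|x|^2$ on $B_1$, and use
$\phi=R^2\phi_1(\cdot/R)$ with large $R$ in (\ref{weak}) for $u_k$. Both $\Delta\phi$ and
$H_\phi$ are bounded independently of $R$. They equal $4$ on $B_R$ and $2$ on
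$B_R\times B_R$ respectively, and $|H_\phi|\leq C/R$ if one of the two points lies outside
$B_{R^2}$. As $k\to\infty$, the right hand side of (\ref{weak}) therefore differs from
$4m_0-m_0^2/2\pi$ by at most $C\nu_s(\R^2\setminus B_R)+C/R+o(1)$. We integrate over
$s\in[-1,0]$ and let first $k\to\infty$, then $R\to\infty$. Dominated convergence gives
$-8\pi\sum_j|q_j|^2=4m_0-m_0^2/2\pi=-32\pi n(n-1)$.
\QED

A priori, a solution close to a singular one might concentrate almost $8\pi$, spread out
again, and live much longer. The next statement excludes this.

\begin{prp}\label{prp cont}
The function $T^*:X\to(0,\infty]$ is continuous.
\end{prp}
\Proof
Otherwise, by lower semicontinuity, there are $u_0^k\to u_0$ and $\delta>0$ with
$T=T^*(u_0)<\infty$ and $T^*(u_0^k)\geq T+\delta$. Then $u^k(T)\wto\mu_T$ by (\ref{conv}),
and $\mu_T$ has a supercritical point by lemma~\ref{lem quant}. But $T^*(u^k(T))\geq\delta$,
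in contradiction to corollary~\ref{cor super}.
\QED

\noindent
{\bf Proof of theorem \ref{thm main}:}\\
Our initial data consist of $N$ bumps and a fixed dilute background. We will adjust the
centres and widths of the bumps so that at time $T$ the solution is still smooth, but has
one quantum of mass in each of $N$ given small disjoint discs. The parameters will stay in
a compact set as these discs shrink and run into each other.

Fix $m>8\pi$ with $Nm\leq\min\{M,8\pi N+1\}$, and $R_0>1+\max|x_j|$. Let
$\chi\in C_c^\infty(B_1,[0,1])$ equal $1$ on $B_{1/2}$. Choose $R_1\geq2R_0$ so large that the
right hand side of (\ref{lip}) is at most $1$ for $|t-s|\leq T$ and for each of the functions
\begin{equation}\label{cutoffs}
\chi\bigl(\tfrac{x}{R_1}\bigr),\qquad
1-\bigl(1-\chi\bigl(\tfrac{x}{R_1}\bigr)\bigr)\bigl(1-\chi\bigl(\tfrac{x-\xi}{R_1}\bigr)\bigr),
\quad\xi\in\R^2 .
\end{equation}
Fix $b\in C_c^\infty(\R^2)$ of mass $M-Nm$ that vanishes on $B_{R_1}$ and satisfies
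$0\leq b\leq(\pi R_1^2)^{-1}$. Let $g$ be the standard mollifier, equal to
$c\exp(-1/(1-|x|^2))$ on $B_1$ and of integral $1$, and let
$g_\lambda=\lambda^{-2}g(\cdot/\lambda)$. For
$p=(p_1,\ldots,p_N)\in\cP:=(\R^2\times(0,\infty))^N$ with $p_j=(y_j,\lambda_j)$ let $u_p$ be
the solution with
$$
u_p(0)=b+m\sum_{j=1}^N g_{\lambda_j}(\,\cdot-y_j) ,
$$
and write $T^*(p)$ for its lifespan. The second cutoff in (\ref{cutoffs}) gives
\begin{equation}\label{budget}
\int_{B_{R_0}\cup B_1(\xi)}u_p(t)\;\leq\;8\pi N+3
\qquad\text{for all}\;\;\xi\in\R^2,\;\; t\leq T,\;\; t<T^*(p).
\end{equation}
The sets here are open, so this bound passes to weak limits.

We measure local mass with the weight $\kappa(x)=\max\{1-|x|^2,0\}$ by
\begin{equation}\label{J}
J_r(\mu,a)=\int\kappa\bigl(\tfrac{x-a}r\bigr)^2\rd\mu(x),\qquad
\nabla_aJ_r(\mu,a)=\frac4r\int\tfrac{x-a}r\,\kappa\bigl(\tfrac{x-a}r\bigr)\,\rd\mu(x).
\end{equation}
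Let $z_1,\ldots,z_N\in B_{R_0-1}$ be distinct, let $0<d\leq1$ be a lower bound for their
mutual distances, and let $0<r<d/4$ be so small that
\begin{equation}\label{r small}
Nm\,\|g_{d/4}\|_\infty\,\pi r^2<8\pi .
\end{equation}
The discs $D_j=B_r(z_j)\subset B_{R_0}$ are disjoint. Consider the $3N$ equations
\begin{equation}\label{target}
J_r(\mu,z_j)-8\pi=0,\qquad\nabla_aJ_r(\mu,z_j)=0,\qquad j=1,\ldots,N .
\end{equation}
They imply $\mu(D_j)\geq8\pi$ for all $j$. Their left hand sides for $\mu=u_p(t)$ define a
continuous map
$$
\Psi:\;\cO=\bigl\{(p,t)\in\cP\times[0,T]\;\big|\;t<T^*(p)\bigr\}\;\longrightarrow\;\R^{3N}
$$
on an open subset of $\cP\times[0,T]$. It is invariant under the symmetric group
$\mathfrak S_N$, which permutes the $p_j$. Let $\cZ=\Psi^{-1}(0)$. We proceed in five steps.

\medskip\noindent
{\bf Step 1:} {\it A measure $\mu$ that satisfies the bound (\ref{budget}) and the equations
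(\ref{target}) has no supercritical point.}

Suppose that $\xi$ is such a point. The discs $D_j$ already contain $N$ quanta. So by
(\ref{budget}) the point $\xi$ lies in some $D_j$, and the nonnegative measure
$\mu'=\mu-8\pi\delta_\xi$ satisfies $\mu'(D_j)\leq3$. After translation and scaling
$D_j=B_1$, and (\ref{target}) reads
$$
\int\kappa^2\,\rd\mu'=8\pi\bigl(1-\kappa(\xi)^2\bigr),\qquad
\int x\,\kappa\,\rd\mu'=-8\pi\,\xi\,\kappa(\xi).
$$
The first integral is positive since $\xi$ lies in the support of $\mu'$. Hence $\xi\neq0$.
It is also at most $3$, hence $\kappa(\xi)^2>\frac12$. On the other hand, the Cauchy--Schwarz
inequality and $1-\kappa(\xi)^2\leq2|\xi|^2$ give
$$
64\pi^2|\xi|^2\kappa(\xi)^2\;\leq\;3\int\kappa^2\,\rd\mu'\;\leq\;48\pi|\xi|^2 .
$$
This implies $\kappa(\xi)^2\leq\frac3{4\pi}<\frac12$, a contradiction.

\medskip\noindent
{\bf Step 2:} {\it The set $\cZ$ is compact. On $\cZ$, all $|y_j|$ and $\lambda_j$ are bounded
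above independently of $z_1,\ldots,z_N$ and $r$.}

If $(p,t)\in\cZ$, then $u_p(t)$ has mass at least $8\pi N$ in $B_{R_0}$. By the first cutoff in
(\ref{cutoffs}), $u_p(0)$ has mass at least $8\pi N-1\geq Nm-2$ in $B_{R_1}$. So each bump has
mass at least $m-2$ in $B_{R_1}$. This bounds $\lambda_j$, and then $|y_j|\leq R_1+\lambda_j$.

Now take a sequence $(p^k,t_k)\in\cZ$. We may assume that $t_k\to t$, $y_j^k\to y_j$, and
$\lambda_j^k\to\lambda_j\geq0$. Suppose first that some $\lambda_j=0$. Then $u_{p^k}(0)$
converges to a measure $\mu$ with an atom of mass at least $m>8\pi$.
Corollary~\ref{cor super} gives $t_k<T^*(p^k)\to0$, so $u_{p^k}(t_k)\wto\mu$ by (\ref{lip}).
Thus $\mu$ satisfies (\ref{budget}) and (\ref{target}), contrary to step~1.

Hence $p^k\to p\in\cP$, and proposition~\ref{prp cont} gives $t\leq T^*(p)$. If
$t=T^*(p)$, then by (\ref{conv}) and lemma~\ref{lem quant} the limit of $u_{p^k}(t_k)$ again
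contradicts step~1. So $(p,t)$ lies in $\cO$, and therefore in $\cZ$.

\medskip\noindent
{\bf Step 3:} {\it The smooth map $\Psi(\cdot,0)$ has exactly one $\mathfrak S_N$-orbit of zeros,
and these zeros are nondegenerate.}

Let $p$ be a zero. By (\ref{r small}), every $D_j$ must meet the support of a bump of width
less than $d/4$. Such a support meets at most one of the closed discs $\overline{D_j}$.
There are only $N$ bumps, so after a permutation the $j$-th bump meets $D_j$ and no other
closed disc. Near $p$ the equations thus decouple. Normalizing $D_j=B_1$, the $j$-th group
becomes
$$
h(y,\lambda)=8\pi,\quad\nabla_yh(y,\lambda)=0,\qquad\text{where}\quad
h(y,\lambda)=m\int\kappa(x)^2g_\lambda(x-y)\,\rd x .
$$
The function $h$ is radial in $y$. For $y=(s,0)$ with $s>0$, let $\bar x$ be the reflection
of $x$ in the second axis and $B^+$ the right half of $B_1$. Then
$$
\pd_sh=m\int_{B^+}\pd_1(\kappa^2)(x)\,\bigl(g_\lambda(x-y)-g_\lambda(\bar x-y)\bigr)\,\rd x .
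$$
The first factor is negative. The second is nonnegative, and it is positive on
$B^+\cap B_\lambda(y)$, which is nonempty if $h>0$. So $y=0$ at any solution.
The function $h(0,\lambda)=m\int\kappa(\lambda x)^2g(x)\,\rd x$ decreases from $m$ to $0$ with
negative derivative, so it equals $8\pi$ for exactly one $\lambda$. In the original scale this
width is less than $d/4$ by (\ref{r small}), so we do obtain a zero of $\Psi(\cdot,0)$.
It is nondegenerate, because $\pd_\lambda\nabla_yh(0,\lambda)=0$ and $\nabla_y^2h(0,\lambda)$ is
a multiple of the identity with trace $-m\int\nabla(\kappa^2)\cdot\nabla g_\lambda<0$.

\medskip\noindent
{\bf Step 4:} {\it There exists $p\in\cP$ with $(p,T)\in\cZ$.}

Suppose not. By step~2 we can choose an invariant open neighbourhood $V\subset\cO$ of $\cZ$
whose closure is a compact subset of $\cO\cap\{t<T\}$. Then $|\Psi|>2\varepsilon$ on
$\overline V\setminus V$ for some $\varepsilon>0$. There is a smooth invariant map
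$\tilde\Psi:\cP\times[0,T]\to\R^{3N}$ with $|\tilde\Psi-\Psi|<\varepsilon$ on $\overline V$ and
$\tilde\Psi(\cdot,0)=\Psi(\cdot,0)$. Indeed, approximate $\Psi$ by a smooth map on the union of
$\overline V$ and its projection to $\{t=0\}$, average over $\mathfrak S_N$, and subtract the
error at $(p,0)$.

The set of $(p,t)$ with $p_i=p_j$ for some $i\neq j$ is a finite union of manifolds of
dimension $3N-2$, so its image under $\tilde\Psi$ has measure zero. By Sard's theorem there
are arbitrarily small $q\in\R^{3N}$ outside this image that are regular values of both
$\tilde\Psi$ and $\tilde\Psi(\cdot,0)$. For $|q|<\varepsilon$ the set
$\Gamma=\tilde\Psi^{-1}(q)\cap V$ is a compact $1$-manifold with boundary $\Gamma\cap\{t=0\}$,
and $\mathfrak S_N$ acts freely on it. For small $q$ this boundary is a single orbit, by
step~3 and the inverse function theorem. So $\Gamma/\mathfrak S_N$ is a compact $1$-manifold
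with exactly one boundary point, which is impossible.

\medskip\noindent
{\bf Step 5:} {\it Passage to the limit.}

For each $k$ choose distinct points $z_1^k,\ldots,z_N^k$ and an admissible radius $r_k$, such
that $z_j^k\to x_j$ and $r_k\to0$. Step~4 provides $p^k$ with $T^*(p^k)>T$ such that
$u_{p^k}(T)$ has mass at least $8\pi$ in each of the disjoint discs $B_{r_k}(z_j^k)$.
The centres and widths are bounded by step~2. The widths are also bounded away from zero,
since otherwise $T^*(p^k)\to0$ along a subsequence by corollary~\ref{cor super}.
So a subsequence converges to some $p\in\cP$, and $T^*(p)\geq T$ by
proposition~\ref{prp cont}. By (\ref{conv}), the measure $\mu_T$ of the solution $u_p$
satisfies (\ref{budget}) and
$$
\mu_T\;\geq\;8\pi\sum_{j=1}^N\delta_{x_j}.
$$
In particular $T^*(p)=T$. By lemma~\ref{lem quant} the singular part of $\mu_T$ consists of
whole quanta, and (\ref{budget}) leaves no room for a further one at any point. So
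$u_0=u_p(0)$ has all the required properties.
\QED

In a symmetry class we can say where the multiple collapses lie in the space of data, and
what the collision looks like.

\begin{thm}\label{thm polygon}
Let $N\geq2$ and $8\pi N<M<8\pi(N+1)$. Let $Y\subset X$ be the convex set of data of mass $M$
that are invariant under the symmetry group of a fixed regular $N$-gon centred at $0$.
Every $u_0\in Y$ blows up at a finite time $T$, and $Y=Y_1\cup Y_2\cup Y_3$ according to the
singular part of $\mu_T$:
\begin{align*}
Y_1:&\quad 8\pi\delta_0 ,\\
Y_2:&\quad\text{$N$ distinct atoms of mass $8\pi$, none of them at $0$},\\
Y_3:&\quad 8\pi N\delta_0 .
\end{align*}
The sets $Y_1$ and $Y_2$ are nonempty and open in $Y$. Hence every path in $Y$ from $Y_1$ to
$Y_2$ meets $Y_3$. For $u_0\in Y_3$, the convergence (\ref{tangent}) holds without passing to a
subsequence, and the $q_j$ are the vertices of a regular $N$-gon with $|q_j|=2\sqrt{N-1}$.
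\end{thm}
\Proof
Theorem~\ref{thm virial} with a large radius gives $T<\infty$. By uniqueness, $\mu_T$ is
invariant, and it contains at most $N$ quanta. Every orbit other than $\{0\}$ has at least
$N$ points. So either $u_0\in Y_2$ or $S=\{0\}$. In the second case the set $\{q_j\}$ in
(\ref{tangent}) is invariant too, so it is $\{0\}$ or a regular $N$-gon. This gives the three
classes, and lemma~\ref{lem quant} gives the radius of the $N$-gon. Only two $N$-gons of
this radius are invariant. The set of limits in (\ref{tangent}) is connected, so it consists
of one of them.

Radial data lie in $Y_1$, since for them $S$ and $\{q_j\}$ are invariant under all rotations.
Next, place bumps $\frac MN g_\lambda$ at the vertices of the fixed $N$-gon. As $\lambda\to0$
their lifespan tends to $0$ by corollary~\ref{cor super}. By (\ref{lip}) no quantum can reach
the origin in that time, so these data lie in $Y_2$ for small $\lambda$.

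Finally, let $u_0^k\to u_0$ in $Y$. The measures at the respective blowup times converge by
proposition~\ref{prp cont} and (\ref{conv}). They are tight, since they and their limit all
have mass $M$. So the property of having an atom of mass at least $8\pi$ at $0$ passes to the
limit, and $Y_1\cup Y_3$ is closed. So does the property of having mass at least $8\pi N$ on
some set of at most $N$ points, and $Y_2\cup Y_3$ is closed.
\QED

We end this section by comparing these results with earlier work.

For {\bf mass quantization}, the estimate (\ref{lip}), the finiteness of $S$, and the lower
bound $8\pi$ go back to Senba and Suzuki \cite{SS} in bounded domains. The integrality of the
multiplicities and the description by parabolic rescaling are due to Suzuki \cite{Su}, see
also Chen, Li, and Wang \cite{CLW} and, for the plane, the account in
\cite[Section~1.1]{CGMN2}. Our proof of lemma~\ref{lem quant} follows their rescaling
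strategy, and we claim no novelty for it.

For {\bf simple collapses}, of mass $8\pi$, solutions with precise asymptotics were
constructed in \cite{HV,RS,CGMN1}. Buseghin, D\'avila, del Pino, and Musso \cite{BDPM}
obtained simultaneous simple collapses at any finite number of points. Radial solutions
have been classified, see \cite{BC}.

For {\bf multiple collapses}, the closest result is the $16\pi$ solution of \cite{CGMN2}. It
has the symmetry of theorem~\ref{thm polygon} with $N=2$, and its two bubbles sit at distance
$(2+o(1))\sqrt{T-t}$ from the origin, as in that theorem. Its authors expect it to be a
threshold between one central and two separate simple collapses. Theorem~\ref{thm polygon}
proves a topological form of this picture for all $N$. Their construction rests on a
spectral analysis of the linearized equation, and it determines the width of the bubbles.
Our argument covers all multiplicities and needs no symmetry, but it does not give this
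blowup rate.

For the {\bf semilinear heat equation}, Merle \cite{M} prescribed blowup points by combining
the continuity of the blowup time with a degree argument, and we have borrowed this general
plan. The additional point here is that the bounds on the data come only from counting
quanta. They do not see the distances between the target points, so these points are allowed
to merge.

\section{Mean value and virial inequalities}
\label{ineq}

This section contains the two inequalities on which section~\ref{quant} rests. From that
section we only use the notation, the local theory, and (\ref{weak}), (\ref{lip}).
We denote closed parabolic cylinders by
$Q_r(x_0,t_0)=\overline{B_r(x_0)}\times[t_0-r^2,t_0]$, and we omit the centre when it is clear.

The first theorem is a scale invariant form of the known local regularity below $8\pi$,
cf.\ \cite{SS,Wei,CLW}. We include a proof, which combines the Heinz trick as presented in
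\cite{W} with a Gaussian monotonicity formula of the kind used by Wei \cite{Wei}.

\begin{thm}\label{thm mean}
For all $M>0$ and $m<8\pi$ there is a constant $C$ with the following property. Let $u$ be a
solution of mass at most $M$, let $r^2<t_0<T^*(u_0)$, and suppose that
$$
\int_{B_r(x_0)}u(t)\leq m\qquad\text{for all}\;\; t\in[t_0-r^2,t_0].
$$
Then $r^2u+r|\nabla\Phi_u|\leq C$ on $Q_{r/4}(x_0,t_0)$, and
$$
u(x_0,t_0)\;\leq\;Cr^{-4}\int_{Q_r(x_0,t_0)}u .
$$
\end{thm}

The linear input is the following special case of the results of Aronson and Serrin
\cite{AS}.

\begin{prp}\label{prp linear}
Let $w\geq0$ be a classical solution of $\pd_tw=\Delta w-{\rm div}(wV)$ on $Q_1(0,0)$, where
$|V|\leq A$. Then there are $\gamma>0$ and $C$, depending only on $A$, such that
$$
\|w\|_{C^{\gamma}(Q_{1/2})}\leq C\int_{Q_1}w .
$$
Moreover, for every $\theta>0$ the Harnack inequality $w\leq C(A,\theta)\,w(0,0)$ holds on
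$Q_{1/2}\cap\{t\leq-\theta\}$.
\end{prp}

\noindent
{\bf Proof of theorem \ref{thm mean}:}\\
We translate and rescale to $(x_0,t_0)=(0,0)$ and $r=1$. All constants $c,C>0$ depend only on
$M$ and $m$. The function $h(\rho)=(1-\rho)^2\max_{Q_\rho}u$ on $[0,1]$ is maximal at some
$\bar\rho<1$. Write $\max_{Q_{\bar\rho}}u=u(a,s)=\lambda^{-2}$ with $(a,s)\in Q_{\bar\rho}$, and put
$d=\frac12(1-\bar\rho)$. Then $h(\bar\rho)=4d^2\lambda^{-2}$, and
$$
u\leq4\lambda^{-2}\qquad\text{on}\;\;Q_d(a,s)\subset Q_{\bar\rho+d}.
$$
We claim that $\lambda\geq cd$. To prove this we may assume $\lambda<d$. Splitting the integral
in (\ref{KS}) at $|x-y|=\lambda/2$ gives $|\nabla\Phi_u|\leq(2+M/\pi)\lambda^{-1}$ on
$Q_{\lambda/2}(a,s)$. So proposition~\ref{prp linear} provides a time
$s'\in[s-\lambda^2/4,s]$ with $\int_{B_\lambda(a)}u(s')\geq c$.

Move $a$ to the origin, and for $\lambda^2\leq\sigma\leq d^2$ define
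$$
F(\sigma)=\int\phi(x)\,u(x,s'+\lambda^2-\sigma)\,\rd x,\qquad\phi(x)=e^{-|x|^2/4\sigma}.
$$
The times that occur here lie in $[s-d^2,s]$, and $F(\lambda^2)\geq c$. Since
$\pd_\sigma\phi-\Delta\phi=\phi/\sigma$, equation (\ref{weak}) gives
$$
F'=\frac F\sigma+\frac1{4\pi}\iint H_\phi\,u(x)u(y).
$$
For every function $\beta$ on $\R^2$ we have the identity
\begin{equation}\label{identity}
\frac{(x\beta(x)-y\beta(y))\cdot(x-y)}{|x-y|^2}
=\frac{\beta(x)+\beta(y)}2+\frac{(\beta(x)-\beta(y))(|x|^2-|y|^2)}{2|x-y|^2}.
\end{equation}
For $\beta=\phi$ the last term is nonpositive, so $H_\phi\geq-(\phi(x)+\phi(y))/4\sigma$.
Hence the pairs in $B_d\times B_d$ contribute at least $-mF/8\pi\sigma$ to $F'$.
For all other pairs we have $H_\phi\geq-C/(d\sqrt\sigma)$. Indeed, if $|x|,|y|\geq d/2$ this
follows from the same bound. Otherwise $|x-y|\geq d/2$, and we use
$|\nabla\phi|\leq C/\sqrt\sigma$. With $\alpha=\min\{1-\frac m{8\pi},\frac14\}$ we obtain
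$$
\bigl(\sigma^{-\alpha}F\bigr)'\;\geq\;-Cd^{-1}\sigma^{-\alpha-\frac12}.
$$
Integration and $F\leq M$ yield $c\leq F(\lambda^2)\leq C(\lambda/d)^{2\alpha}$, which proves the
claim.

It follows that $h\leq C$, and thus $u\leq C$ on $Q_{1/2}$ in the original coordinates.
Splitting the integral in (\ref{KS}) once more gives $|\nabla\Phi_u|\leq C$ on $Q_{1/4}$.
Then proposition~\ref{prp linear} gives the mean value inequality.
\QED

We now turn to the other side of the threshold. Recall the weighted mass $J_r$ from
(\ref{J}).

\begin{thm}\label{thm virial}
For every $M>0$ there is a constant $K\geq1$ with the following property. Let $u_0\in X$ have
mass at most $M$, and suppose that for some $x_0\in\R^2$ and $r>0$
$$
J_r(u_0,x_0)>8\pi\qquad\text{and}\qquad\int_{B_{Kr}(x_0)}u_0<J_r(u_0,x_0)+1 .
$$
Then $T^*(u_0)\leq r^2$.
\end{thm}

\begin{cor}\label{cor super}
Let $u_0^k\in X$ have bounded masses, and suppose that $u_0^k\wto\mu$, where $\mu$ has a
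supercritical point. Then $T^*(u_0^k)\to0$.
\end{cor}
\Proof
Let $\xi$ be the supercritical point. It lies in the support of the nonnegative measure
$\mu-8\pi\delta_\xi$, so $J_r(\mu,\xi)>8\pi$ for all $r>0$. For all small $r$ we also have
$\mu\bigl(\overline{B_{Kr}(\xi)}\bigr)<\mu(\{\xi\})+1\leq J_r(\mu,\xi)+1$. For each such $r$,
theorem~\ref{thm virial} applies to $u_0^k$ once $k$ is large.
\QED

Localized virial arguments are classical for this equation, see Nagai \cite{N}, and the weight
$\kappa^2$ was used by Biler, Cie\'slak, Karch, and Zienkiewicz \cite{BCKZ}. In those criteria
the localization errors have to be small compared with the excess of mass over $8\pi$.
This does not suffice for proposition~\ref{prp cont}, since at a simple collapse the excess
tends to zero with the radius. In theorem~\ref{thm virial} neither hypothesis nor conclusion
depends on the size of the excess. We achieve this by centring the weight at a critical point
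of $J_r$. Then every error term contains the local second moment as a factor.

\begin{lem}\label{lem virial}
Let $u$ be a solution, and suppose that $\nabla_aJ_r(u(t),a)=0$ for some $t,a,r$. At this time
put
$$
m=\int_{B_r(a)}u,\qquad I=\int_{B_r(a)}\frac{|x-a|^2}{r^2}\,u,\qquad
W=\int_{\R^2\setminus B_r(a)}\frac{r^2}{|x-a|^2}\,u .
$$
Then $J=J_r(u(t),a)$ and its partial derivatives satisfy $J\leq m-I$,
$\;0\leq r\,\pd_rJ\leq4I$, and
$$
\pi r^2\,\pd_tJ\;\geq\;(m-2I)(m-8\pi)-I^2-4IW .
$$
\end{lem}
\Proof
We may assume $a=0$ and $r=1$. The first two assertions follow from $\kappa^2\leq\kappa$ and
$\pd_rJ=4\int|x|^2\kappa\,u$. The function $\kappa^2$ lies in $W^{2,\infty}$. Its gradient is
$-4x\kappa$, and its Laplacian is $16|x|^2-8$ on $B_1$ and zero outside. So (\ref{weak}) reads
\begin{equation}\label{dJ}
\pi\,\pd_tJ=-8\pi(m-2I)+\iint L(x,y)\,u(x)u(y),
\end{equation}
where $L$ is the left hand side of (\ref{identity}) with $\beta=\kappa$. It vanishes if both
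points lie outside $B_1$. The hypothesis says that
\begin{equation}\label{centre}
\int x\,\kappa(x)\,u(x)\,\rd x=0 .
\end{equation}

Firstly, let $x,y\in B_1$. Since $|x|^2-|y|^2=(x+y)\cdot(x-y)$, identity (\ref{identity}) gives
$$
L(x,y)\;\geq\;1-\tfrac12\bigl(|x|^2+|y|^2\bigr)-\tfrac12|x+y|^2
\;=\;1-|x|^2-|y|^2-x\cdot y .
$$
So these pairs contribute at least $m^2-2mI-|P|^2$, where $P=\int_{B_1}x\,u$. By
(\ref{centre}) we have $P=\int_{B_1}x|x|^2u$, and hence $|P|\leq I$.

Secondly, let $|x|<1\leq|y|$. By (\ref{centre}), the integral of $L(x,y)u(x)$ over $x\in B_1$
does not change if we replace $L$ by
$$
L'(x,y)=\kappa(x)\,x\cdot\Bigl(\frac{x-y}{|x-y|^2}+\frac y{|y|^2}\Bigr).
$$
The vector in brackets has length $|x|/(|x-y||y|)$. Moreover $\kappa(x)\leq2(1-|x|)$ and
$|x-y|\geq|y|(1-|x|)$. Therefore $|L'|\leq2|x|^2/|y|^2$. Counted in both orders, these pairs
contribute at least $-4IW$. Inserting the two contributions into (\ref{dJ}) proves the lemma.
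\QED

\noindent
{\bf Proof of theorem \ref{thm virial}:}\\
We let the weight follow the maximum of $J$ and shrink its radius to zero in finite time.
Normalize to $x_0=0$ and $r=1$, write $J_0=J_1(u_0,0)$, and suppose that $T^*(u_0)>1$.
Put $K=4\rho$, where $\rho\geq4$ satisfies $\rho^2\geq M$. If $\rho$ is large enough in terms of
$M$, then (\ref{lip}) with cutoff functions at scale $\rho$ gives for all $t\in[0,1]$
\begin{equation}\label{trap}
\int_{B_{3\rho}}u(t)\leq J_0+\tfrac54,\qquad\int_{B_{\rho/2}}u(t)\geq J_0-\tfrac14 .
\end{equation}
For $0\leq t<1$ define
$$
r(t)=\sqrt{1-t},\qquad j(t)=\max_{|a|\leq\rho}J_{r(t)}(u(t),a).
$$
The function $j$ is continuous, with $j(0)\geq J_0$ and $j\leq M$. For fixed $a$ the function
$J_r(u(t),a)$ is $C^1$ in $(t,r)$, by (\ref{weak}) and the continuity of $u$ in $L^1$.

Consider a time $t$ with $j(t)\geq J_0$. Let $a$ be a maximum point and
$\eta=j(t)-8\pi>0$. By (\ref{trap}) the annulus $B_{3\rho}\setminus B_{\rho/2}$ has mass at most
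$\frac32$, so $|a|=\rho$ is impossible. Hence $a$ is a critical point, and
lemma~\ref{lem virial} applies with $r=r(t)$. Since $B_\rho(a)\subset B_{3\rho}$ and
$m\geq j(t)\geq J_0$, we obtain from (\ref{trap})
$$
I\;\leq\;m-j(t)\;\leq\;\tfrac54\;<\;\tfrac\pi2,\qquad
W\;\leq\;\tfrac54+M\rho^{-2}\;<\;\pi .
$$
The lemma also gives $m-8\pi\geq\eta+I$, and so $m-2I\geq8\pi-I$. Thus
$$
\pi r^2\,\pd_tJ\;\geq\;(8\pi-I)\,\eta+(8\pi-2I-4W)\,I\;\geq\;7\pi\eta+3\pi I .
$$
The shrinking of the radius contributes $r'\,\pd_rJ\geq-2I/r^2$, which is absorbed by the last
term. So the lower right Dini derivative of $j$ satisfies
$$
D_+j(t)\;\geq\;\frac{7\,(j(t)-8\pi)}{1-t}\;>\;0\qquad\text{whenever}\;\;j(t)\geq J_0 .
$$
It follows that $j\geq J_0$ on all of $[0,1)$, and then that $(1-t)^7(j(t)-8\pi)$ is
nondecreasing. Hence $j(t)-8\pi\geq(J_0-8\pi)(1-t)^{-7}$. As $t\to1$ this contradicts
$j\leq M$.
\QED

\end{document}
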